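\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}
\newtheorem*{vojta}{Vojta's inequality}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\kk}{\Bbbk}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ram}{ram}

\title{Dynamical Mordell--Lang and Polarized Endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

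\begin{document}

\begin{abstract}
We deduce from Vojta's inequality, whose proof was recently announced, the dynamical Mordell--Lang conjecture for all polarized endomorphisms of projective varieties over \(\overline\Q\). This includes every endomorphism of \(\P^N\), with no restriction on the point or on the dimension of the subvariety.

The proof rests on an unconditional rigidity theorem: two backward orbits of the generic point ramify in the same way exactly when they have the same image under a canonical equivariant fibration. We use it to show that a Zariski dense orbit which returns infinitely often to a proper subvariety forces the map to be \'etale in the orbifold sense. For such maps \(p\)-adic interpolation applies.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the times at which an orbit of an endomorphism visits a given subvariety. What is known depends on whether the endomorphism is ramified.

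For \'etale maps, Bell, Ghioca and Tucker \cite{BGT} interpolate the orbit by \(p\)-adic analytic functions. Lesieutre and Litt \cite{LL} extended this to non-reduced subschemes and drew consequences for automorphism groups. For a ramified map, the method needs a prime at which the reduced orbit eventually avoids the critical locus, and in high dimension such primes are expected to be scarce \cite{BGH}. We show instead that infinitely many returns constrain the ramification of the map so strongly that almost every prime will do.

Section~\ref{examples} describes the difficulties through examples, and Section~\ref{families} collects facts about invariant families. Section~\ref{rays} proves the rigidity theorem, and Section~\ref{parabolic} treats the maps which are \'etale in the orbifold sense. Sections~\ref{towers} and~\ref{points} relate the ramification of towers of varieties to that of number fields. The main theorem is proved in Section~\ref{mainproof}.

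We turn to the statements. Varieties are irreducible and defined over \(\kk=\overline\Q\). An endomorphism \(f\) of a projective variety is \emph{polarized} if \(f^*H\sim dH\) for an ample divisor \(H\) and an integer \(d\geq2\).

\begin{conjecture}[Dynamical Mordell--Lang]\label{dml}
Let \(f\) be an endomorphism of a quasiprojective variety \(X\) in characteristic zero. For every point \(x\) and closed subset \(V\), the set \(\{n\geq0: f^n(x)\in V\}\) differs by a finite set from a finite union of arithmetic progressions.
\end{conjecture}

Our Diophantine input is the following form of \cite[Conjecture 2.3]{Voj}. Here \(N^{(1)}\) is the truncated counting function and \(\operatorname{d}(P)\) is the logarithmic root discriminant of the field of definition of \(P\).

\begin{vojta}
Let \(W\) be a smooth projective variety over a number field, \(D\) a simple normal crossings divisor, \(A\) an ample divisor, \(\varepsilon>0\) and \(b\geq1\). There is a proper closed subset \(Z\subset W\), depending on all these data, such that
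\[
h_{K_W+D}(P)\leq N^{(1)}(D,P)+\operatorname{d}(P)+\varepsilon h_A(P)+O(1)
\]
for all algebraic points \(P\notin Z\) of degree at most \(b\).
\end{vojta}

A proof was announced in December 2026 \cite[Theorem A]{OAI}; see \cite{Kra} for an account of this announcement and of a second one. We have not checked those proofs, and the reader may treat the inequality as a hypothesis. It is used only in Sections~\ref{points} and~\ref{mainproof}.

\begin{theorem}\label{main}
Granting Vojta's inequality, Conjecture~\ref{dml} holds for every polarized endomorphism of a projective variety over \(\overline\Q\), with \(x\) and \(V\) defined over \(\overline\Q\). Equivalently, a Zariski dense orbit of such a map meets each proper closed subset in a finite set.
\end{theorem}

Automorphisms are covered by \cite{BGT}, so we obtain:

\begin{corollary}
Granting Vojta's inequality, Conjecture~\ref{dml} holds over \(\overline\Q\) for every endomorphism of \(\P^N\).
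\end{corollary}

Fakhruddin \cite{Fak} proved the conjecture for endomorphisms of \(\P^N\) with algebraically independent coefficients, and Xie \cite{Xie} proved it for polynomial maps of \(\mathbb A^2\). Recent work on ramified maps treats split maps \cite{XYZ,Zha} and, under further hypotheses, curves in affine space \cite{YZ}. As in \cite{Xie,YZ}, we begin with a chain of iterated preimages of \(V\). Vojta's conjecture has been applied to iterated preimages before, for example in \cite{Mat}.

Suppose now that \(X\) is normal, and write \(e(D)\) for the ramification index of \(f\) along a prime divisor \(D\). Call \(f\) \emph{parabolic} if there are weights \(w(D)\in\{1,2,\dots,\infty\}\), all but finitely many equal to \(1\), with \(w(f(D))=e(D)w(D)\) for every \(D\). Power maps and Latt\`es maps are examples; see \cite{MYY} for the structure of such maps. Theorem~\ref{main} depends on two unconditional results.

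\begin{theorem}\label{rigidity}
Let \(f\) be a polarized endomorphism of a normal projective variety \(X\). There are a polarized endomorphism \(g\) of a normal projective variety \(Y\) and a dominant rational map \(\pi:X\dashrightarrow Y\), with geometrically irreducible generic fiber and \(\pi\circ f=g\circ\pi\), such that:
\begin{enumerate}
\item two backward orbits of the generic point of \(X\) have the same ramification index at almost every divisorial valuation if and only if they have the same image under \(\pi\);
\item if \(f\) is not parabolic, then \(\dim Y>0\) and \(g\) is not parabolic.
\end{enumerate}
\end{theorem}

The measure on valuations is defined in Section~\ref{rays}. The theorem is close in spirit to Levin's theorem on symmetries of Julia sets \cite{Lev}. It was suggested by the recognizability theorems of Moss\'e and Solomyak for self-similar tilings \cite{Mos,Sol}.

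\begin{theorem}\label{parabolicdml}
A Zariski dense orbit of a parabolic polarized endomorphism meets each proper closed subset in a finite set.
\end{theorem}

Our argument uses number fields and the polarization throughout, and it leaves the following open.

\begin{question}
Does Theorem~\ref{main} hold over \(\mathbb C\)? Does it hold when \(x\) and \(V\) are replaced by closed subschemes, as in \cite{LL}?
\end{question}

\section{Some examples}\label{examples}

Suppose that an orbit meets \(V_0\) in a Zariski dense subset of \(V_0\). Then there is a chain \(V_0\leftarrow V_1\leftarrow\cdots\) of iterated preimages, all with dense rational points over one number field. Such a chain need not be periodic.

\begin{example}
Let \(E\) be an elliptic curve of positive rank, and let \(f(a,b)=(2a+b,-a+2b)\) on \(E^2\). The identity components of \(f^{-k}(E\times0)\) are elliptic curves of unbounded degree, and all have dense rational points. The Bombieri--Lang conjecture says nothing about this chain. It is the \(p\)-adic method that applies here.
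\end{example}

We want to show that this example is typical. After a reduction, the maps \(V_{k+m}\to V_k\) will have little ramification, so their fibers should yield many backward orbits which ramify in the same way. There are two obstacles.

\medskip
\emph{The other points of a fiber.} When \(\dim V_k>1\), a divisor can have small height at one point of a fiber and large height at the rest. We know only about the points of the orbit. Proposition~\ref{convexity} transfers this information to the whole fiber.

\medskip
\emph{Recognizing the past.} We must show that, for a map which is not parabolic, ramification distinguishes backward orbits. For a postcritically finite map such as \(z^2-1\), all backward orbits branch over the same finite set, so the branch locus is of no help. We show that the set of backward orbits with given ramification can be reconstructed from one finite level by a Galois-invariant rule.

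\medskip
Even then, the fibers of \(V_{k+m}\to V_k\) need not detect every direction in \(X\).

\begin{example}\label{memory}
Let \(E\) have complex multiplication by \(\Z[i]\), let \(f=(5,(2+i)^2,(2-i)^2)\) on \(E^3\), and let \(V_k\) be the image of
\[
a\mapsto(5^ka,\ (2-i)^{2k}a,\ (2+i)^{2k}a).
\]
The map \(V_{k+m}\to V_k\) is multiplication by \(25^m\). For \(k\geq m\) the first coordinate is constant on its fibers, although \(V_k\) dominates the first factor. The last step of our proof shows that a factor with this behavior must be parabolic.
\end{example}

\section{Invariant families and divisors}\label{families}

A \emph{system} is a normal projective variety \(X\) with an endomorphism \(f\) and a very ample \(H\) such that \(f^*H\sim dH\), \(d\geq2\). A numerical relation \(f^*H\equiv dH\) suffices, after changing \(H\) \cite[Lemma 2.3]{NZ}. We put \(n=\dim X\) and \(\deg D=D\cdot H^{n-1}\). The map \(f\) is finite of degree \(d^n\), and \(\deg f^*D=d\deg D\). If \(x\) has infinite orbit, the height of \(f^m(x)\) is comparable to \(d^m\) for large \(m\).

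A prime divisor is \emph{totally periodic} if its iterated preimages have finitely many components in all, and \emph{ordinary} otherwise. It is \emph{postcritical} if some iterate of \(f\) is branched along it. Let \(e_l(D)\) be the ramification index of \(f^l\) along \(D\).

\begin{lemma}\label{divisors}
\begin{enumerate}
\item The totally periodic divisors are finite in number, and are permuted by \(f\) and by \(f^{-1}\).
\item There are \(C\) and \(d_1<d\) with \(e_l(D)\leq Cd_1^{\,l}\) for all \(l\) and all ordinary \(D\).
\item Only finitely many components of the iterated preimages of a given prime divisor are postcritical.
\end{enumerate}
\end{lemma}
\begin{proof}
Distinct prime divisors have preimages with no common component. So a finite set closed under taking preimages is permuted by \(f^{-1}\). Each member then satisfies \((f^p)^*D=d^pD\) for some \(p\), and its cycle contains a ramification divisor. This proves (1).

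The orbit of a divisor passes at most once through each non-periodic ramification divisor. Finitely many cycles contain a ramification divisor. If such a cycle is ordinary, of period \(p\), then \((f^p)^*D\) has a component other than \(D\), so \(e_p(D)<d^p\). This proves (2).

For (3), a preperiodic ramification divisor has finitely many images, and any other reaches the given divisor at most once.
\end{proof}

A \emph{cover} of \((X,f)\) is a system \((X',f')\) with a finite surjective equivariant map to \((X,f^p)\), for some \(p\geq1\), such that \(\kk(X')=\kk(X)\cdot f'^*\kk(X')\). A \emph{factor} is a dominant equivariant rational map \(\pi\) to a system \((Y,g)\) with the same \(d\), whose generic fiber is geometrically irreducible.

\begin{lemma}\label{orbits}
Suppose that \(x\) has dense orbit.
\begin{enumerate}
\item On a cover, every point above \(f^{a+pq}(x)\) is the \(q\)-th iterate of a point above \(f^a(x)\). So the points above the orbit lie in finitely many dense orbits.
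\item The indeterminacy locus of a factor is forward invariant. Hence the factor is defined along the orbit and sends it to a dense orbit.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since \(X\) is normal, every component of \(X\times_{f^p,X}X'\) dominates \(X'\). By the condition on function fields, \(X'\) maps birationally onto a component of degree \(d^{np}\) over \(X'\). There is therefore no other component, and \(f'\) is surjective on fibers.

(2) If \(\pi\) is defined at \(f(z)\), then \(g\circ\pi\) is defined at \(z\). So is \(\pi\), because \(g\) is finite and \(X\) is normal.
\end{proof}

Let \(L\) be a subvariety of \(X\) over an algebraically closed extension of \(\kk\). The \emph{type} of \(L\) is the closure over \(\kk\) of its Chow point \([L]\). The next lemma is a variant of the Chow reduction of \cite{Nak}.

\begin{lemma}\label{chow}
Suppose that \(L\) lies in no proper closed \(\kk\)-subset of \(X\), and that \(f^p(L)\) has the same type as \(L\). Let \(Y\) be the normalization of this type and \(U\subset X\times Y\) the universal family. Then \(U\to X\) is generically finite, the normalization \(X'\) of \(X\) in \(\kk(U)\) is a cover, and \(X'\dashrightarrow Y\) is a factor.
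\end{lemma}
\begin{proof}
Replace \(f\) by \(f^p\) and put \(\rho=\dim L\). Since \(L\) and \(f(L)\) have the same degree, \(f_*[L]=d^\rho[f(L)]\). Push-forward and multiplication by \(d^\rho\) are thus morphisms from \(Y\) to a Chow variety with the same image, and the second is the normalization of that image. We obtain \(g:Y\to Y\) with \(g([L])=[f(L)]\).

If \(M\) is the Chow polarization and \(U_C\) is the family over a curve \(C\to Y\), then \(M\cdot C=H^{\rho+1}\cdot U_C\). Pushing \(U_C\) forward by \(f\) gives \(d^{\rho+1}M\cdot C=d^\rho g^*M\cdot C\). So \(g^*M\equiv dM\), and \(F=(f\times g)|_U\) has degree \(d^{\dim U}\).

For general \((z,y)\in U\), the member \(L_y\) is the only component of \(f^{-1}(L_{g(y)})\) through \(z\), since \(f\) is \'etale at \(z\). Hence \((z,y)\) is determined by \(z\) and \(F(z,y)\). This gives \(\kk(U)=\kk(X)\cdot F^*\kk(U)\) and \(\deg F\leq\deg f\). As \(U\) dominates \(X\), it follows that \(\dim U=n\).
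\end{proof}

Taking for \(L\) a generic fiber, we see that an \(f^*\)-stable subfield which is algebraically closed in \(\kk(X)\) is the function field of a factor.

\section{Ramification along backward orbits}\label{rays}

Let \(\F\) be an algebraic closure of \(\kk(X)\), let \(G=\Gal(\F/\kk(X))\), and let \(\omega_0\in X(\F)\) be the generic point. A \emph{ray} is a sequence \(\alpha=(\alpha_l)_{l\geq0}\) in \(X(\F)\) with \(\alpha_0=\omega_0\) and \(f(\alpha_{l+1})=\alpha_l\). The rays form a compact space on which \(G\) acts transitively. Write \(\kk(\alpha)=\bigcup_l\kk(\alpha_l)\). Fix a ray \(\omega\), put \(\omega_{-l}=f^l(\omega_0)\), and choose a \(\kk\)-automorphism \(s\) of \(\F\) with \(s(\omega_l)=\omega_{l+1}\) for all \(l\in\Z\).

For each ordinary \(D\), give the set of extensions of \(\operatorname{ord}_D\) to \(\F\) its \(G\)-invariant measure of mass \(\deg D\). Let \(\mu\) be the sum of these measures and \(\|\cdot\|\) the \(L^1\) norm. For a field \(\kk(X)\subset E\subset\F\), define
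\[
\varphi_E(v)=1/[v(E^\times):\Z].
\]
For a point, a ray or a set of points, we use the same notation for the field it generates. By Abhyankar's lemma, the value group of a compositum is the sum of the value groups.

Let \(E\) be finite over \(\kk(X)\), and let \(\Gamma\) be a prime divisor on the normalization of \(X\) in \(E\), lying over an ordinary divisor. Then
\begin{equation}\label{mass}
\int_{v\text{ centered on }\Gamma}\varphi_E\,d\mu=\frac{\Gamma\cdot H^{n-1}}{[E:\kk(X)]}.
\end{equation}
This has three consequences.

\emph{Scaling.} Up to normalization \(s\) permutes our valuations, and it carries \(\varphi_E\mu\) to \(d\,\varphi_{sE}\mu\). So \(\|\varphi_{sE}-\varphi_{sE'}\|=d^{-1}\|\varphi_E-\varphi_{E'}\|\).

\emph{Continuity.} The norm \(\|1-\varphi_{\omega_1}\|\) is finite. So there is a constant \(\kappa\) with \(\|\varphi_{\alpha_l}-\varphi_\alpha\|=\kappa d^{-l}\) for all \(\alpha\) and \(l\). In particular \(1-\varphi_\alpha\in L^1\) depends continuously on \(\alpha\).

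\emph{Transience.} The valuations whose center at level \(l\) of \(\alpha\) is a given ordinary \(D\) have measure \(e_l(D)d^{-l}\deg D\). This is summable by Lemma~\ref{divisors}. So the centers of almost every valuation eventually leave any finite set of divisors, and \(\varphi_\alpha>0\) almost everywhere.

\medskip
Call two rays \emph{equivalent} if \(\varphi_\alpha=\varphi_{\alpha'}\) almost everywhere. This is the relation in Theorem~\ref{rigidity}. The map \(f\) is parabolic exactly when all rays are equivalent. Indeed, given weights \(w\), transience shows that \(\varphi_\alpha=1/w(D)\) almost everywhere over \(D\). Conversely, if \(\varphi_\omega\) is \(G\)-invariant, this formula defines \(w\) on ordinary divisors, and we put \(w=\infty\) on the others.

Let \(B_f\) be the union of the singular locus of \(X\), the totally periodic divisors, and the ordinary divisors over which \(\varphi_\omega<1\) almost everywhere. There are finitely many of the last kind, since \(\kappa<\infty\).

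\begin{lemma}\label{purity}
If \(E/\kk(X)\) is finite Galois and \(\varphi_E\geq\varphi_\omega\) almost everywhere, then the normalization of \(X\) in \(E\) is \'etale over \(X\setminus B_f\).
\end{lemma}
\begin{proof}
If it is branched along an ordinary \(D\), then \(\varphi_E<1\) at every valuation over \(D\). Now apply purity of the branch locus.
\end{proof}

We begin the proof of Theorem~\ref{rigidity} by constructing \(\pi\). Let \(T\) be the equivalence class of \(\omega\) and \(T_l=\{\alpha_l:\alpha\in T\}\). Then \(s(T_l)\subset T_{l+1}\). For \(l\in\Z\) let \(S_l=\bigcup_m s^{-m}(T_{l+m})\). This is the set of \(l\)-th entries of the two-sided orbits which agree with \(\omega\) at all sufficiently negative levels and have the same value groups as \(\omega\) almost everywhere. Let \(L_l\) be the Zariski closure of \(S_l\) in \(X_\F\).

\begin{lemma}\label{fibration}
There is a factor \(\pi:X\dashrightarrow Y\) such that \(L_l\) is the closure of the fiber through \(\omega_l\). In particular, equivalent rays have the same image.
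\end{lemma}
\begin{proof}
We have \(s(L_l)=L_{l+1}\) and \(f(L_{l+1})=L_l\). The number of components of \(L_l\) is therefore independent of \(l\), as is the number through \(\omega_l\). So \(f\) induces bijections on both sets. Every component of \(L_0\) contains a point of \(S_0\), which some \(f^m\) sends to \(\omega_{-m}\). Hence every component passes through \(\omega_0\). Any point of \(S_0\) could have been used in place of \(\omega_0\), so every component contains \(S_0\). Thus \(L_0\) is irreducible.

Lemma~\ref{chow} now applies with \(p=1\), and gives \(\kk(\omega_l,[L_l])=\kk(\omega_l,[L_0])\). The set \(S_0\) is stable under \(\Gal(\F/\kk(\omega))\), so \([L_0]\) is rational over some \(\kk(\omega_l)\). Then so is \([L_l]\). Applying \(s^{-l}\) shows that \([L_0]\) is rational over \(\kk(\omega_0)\). So \(U\to X\) is birational.
\end{proof}

Call a valuation \emph{horizontal} if it is trivial on \(\kk(Y)\), and \emph{vertical} otherwise. Both classes are stable under \(G\) and \(s\). Write \(\|\cdot\|_h\) for the norm on horizontal valuations.

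The next lemma says that the finite set \(T_l\) already carries nearly all the horizontal ramification of the infinite ray. Its proof uses a filtration by order of vanishing, as in \cite{CZ}.

\begin{lemma}\label{determinant}
We have \(\|\varphi_{T_l}-\varphi_\omega\|_h=o(d^{-l})\).
\end{lemma}
\begin{proof}
We may assume that \(\rho=\dim L_0>0\). Put \(\mu'=\varphi_\omega\mu\) and
\[
\cR_l(\alpha)=\{v:\varphi_{\alpha_l}(v)\neq\varphi_\alpha(v)\},\qquad
\cB_l=\{v\text{ horizontal}:\varphi_{T_l}(v)\neq\varphi_\omega(v)\}.
\]
Up to null sets, the \(\cB_l\) decrease and \(\cB_l\subset\cR_l(\alpha)\) for every \(\alpha\in T\). Since \(s(T_l)\subset T_{l+1}\), the numbers \(d^l\mu'(\cB_l)\) decrease to a limit \(c\). The set \(\cR_0(\omega)\) has \(\mu\)-measure at most \(2\kappa\), and \(\mu\) is absolutely continuous with respect to \(\mu'\). If \(c=0\), scaling therefore gives \(\int_{\cB_l}\varphi_{\omega_l}d\mu=o(d^{-l})\), which implies the lemma.

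Suppose that \(c>0\). The disjoint sets \(\cB'_l=\cB_l\setminus\cB_{l+1}\) have \(\mu'(\cB'_l)\geq cd^{-l}/2\). Choose \(D\in|bH|\), for some \(b\), containing the centers of all valuations in \(\cR_0(\omega)\) outside a set of \(\mu'\)-measure \(c/8\). By scaling, for every \(\alpha\in T\),
\begin{equation}\label{mostly}
\mu'\{v\in\cB_l:\text{the center of \(v\) at \(\alpha_l\) is not in }D\}\leq cd^{-l}/8.
\end{equation}

Fix \(0<\theta<1\) with \((1-\theta)^\rho>3/4\). Take any integer \(N\), and then take \(a\) large. Choose sections \(\sigma_1,\dots,\sigma_M\in H^0(X,aH)\) whose restrictions form a basis of the space \(\Lambda\) of restrictions of such sections to \(L_0\), over \(\overline{\kk(Y)}\). For \(0\leq i<N\) put
\[
t_i=\lfloor\theta a/(bd^i)\rfloor\geq\theta a/(2bd^i).
\]
The elements of \(\Lambda\) divisible by the equation of \(t_i(f^i)^*D\) form a subspace of dimension at least \(3M/4\).

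Since \(S_0\) is dense in \(L_0\), there are \(z_1,\dots,z_M\in S_0\) with \(\Delta=\det(\sigma_q(z_j))\neq0\). Apply \(s^J\), with \(J\geq N\) so large that all the \(z_j\) then lie in \(T_J\). Now \(\Delta\) is a section of a line bundle of class \(Mad^{-J}H\) on the normalization of \(X\) in \(\kk(T_J)\). By \eqref{mass},
\begin{equation}\label{liouville}
\int v(\Delta)\,d\mu\leq Mad^{-J}H^n.
\end{equation}

For horizontal \(v\), a change of basis of \(\Lambda\) does not change \(v(\Delta)\). Let \(u_i(v)\) be the number of \(j\) for which the center of \(v\) at \(f^i(z_j)\) lies in \(D\). Expanding \(\Delta\) in a basis adapted to the subspace above gives, almost everywhere,
\[
v(\Delta)\geq(u_i(v)-M/4)\,t_i\,\varphi_\omega(v).
\]
Together with \eqref{mostly}, this yields
\[
\int_{\cB'_{J-i}}v(\Delta)\,d\mu\geq Mt_i\Bigl(\frac34\cdot\frac c2-\frac c8\Bigr)d^{\,i-J}\geq\frac{c\theta}{8b}\,Mad^{-J}.
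\]
Summing over \(i\) and using \eqref{liouville}, we get \(Nc\theta\leq8bH^n\). This is false for large \(N\).
\end{proof}

\begin{lemma}\label{recognize}
For any two rays, \(\|\varphi_\alpha-\varphi_{\alpha'}\|_h=0\).
\end{lemma}
\begin{proof}
Let \(T'\supset T\) be the closed set of rays \(\alpha\) with \(\|\varphi_\alpha-\varphi_\omega\|_h=0\), and \(T'_l\) its set of \(l\)-th entries. By compactness there is \(c>0\) such that \(\|\varphi_\beta-\varphi_\omega\|_h\geq c\) whenever \(\beta_1\notin T'_1\). By transitivity and scaling, every ray \(\beta\) satisfies
\begin{equation}\label{gap}
\beta_l\in T'_l\ \text{ and }\ \|\varphi_\beta-\varphi_\omega\|_h<cd^{-l}\quad\Longrightarrow\quad\beta_{l+1}\in T'_{l+1}.
\end{equation}
On almost all horizontal valuations, \(\varphi_\omega\leq\varphi_{T'_l}\leq\varphi_{T_l}\). So by Lemma~\ref{determinant} there is \(m\) with \(\|\varphi_{T'_l}-\varphi_\omega\|_h<cd^{-l}/2\) for all \(l\geq m\).

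Suppose that \(\sigma\in G\) preserves the set \(T'_l\), where \(l\geq m\). Then it fixes \(\varphi_{T'_l}\), so \(\|\varphi_{\sigma\alpha}-\varphi_\omega\|_h<cd^{-l}\) for every \(\alpha\in T'\). By \eqref{gap}, \(\sigma\) preserves \(T'_{l+1}\).

By induction, the stabilizer of \(T'_m\) preserves \(T'\). This stabilizer is open in \(G\), so its orbit through \(\omega\) is open. Hence \(T'\) contains every ray through \(\omega_l\) for some \(l\). Applying \(s^{-l}\), we see that it contains every ray.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigidity}]
All but finitely many vertical prime divisors of \(X\) dominate a prime divisor of \(Y\) and appear in its pullback with multiplicity one. By transience, for each ray \(\alpha\),
\begin{equation}\label{vertical}
v(\kk(\alpha)^\times)=v(\kk(\pi\alpha)^\times)\quad\text{for almost every vertical }v.
\end{equation}
With Lemmas~\ref{fibration} and~\ref{recognize}, this proves (1).

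The same argument shows that almost every vertical \(v\) is centered on a prime divisor of \(Y\). That divisor is ordinary, because the group in \eqref{vertical} is discrete. Also \(G\) surjects onto the absolute Galois group of \(\kk(Y)\), so null sets of valuations for \(Y\) pull back to null sets. If \(g\) is parabolic, or if \(Y\) is a point, then \eqref{vertical} and Lemma~\ref{recognize} show that all rays of \(X\) are equivalent. This proves (2).
\end{proof}

\section{Dynamical Mordell--Lang in the parabolic case}\label{parabolic}

The stratification in the next proof is of the kind used in \cite{GKP}.

\begin{proof}[Proof of Theorem~\ref{parabolicdml}]
Let \(\mathbb M\subset\F\) be the largest extension of \(\kk(\omega)\) with \(\varphi_{\mathbb M}=\varphi_\omega\). It is stable under \(s\), and under \(G\) because \(f\) is parabolic. For \(y\in X(\mathbb C)\), let \(m(y)\leq\infty\) be the supremum of the local degrees over \(y\) of the finite Galois covers of \(X\) inside \(\mathbb M\). Since \(s\) identifies \(\mathbb M/\kk(\omega_0)\) with \(\mathbb M/\kk(\omega_1)\),
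\begin{equation}\label{localdegree}
m(f(y))=\deg_y(f)\,m(y).
\end{equation}

All these covers are \'etale outside \(B_f\), by Lemma~\ref{purity}. Fix a finite triangulation of \(X(\mathbb C)\) in which \(B_f\) is a subcomplex. For each cover, the set where the local degree is at least \(j\) is Zariski closed and is a union of open simplices. So the sets \(X^{(j)}=\{m\geq j\}\) are closed, and only finitely many of them are distinct.

By \eqref{localdegree}, each \(X^{(j)}\) is forward invariant, and the proper closed set \(\Sigma=\{m=\infty\}\) satisfies \(f^{-1}(\Sigma)=\Sigma\). Moreover \(f\) is \'etale outside
\[
\Sigma\cup\bigcup_j\bigl(f^{-1}(X^{(j)})\setminus X^{(j)}\bigr).
\]
A point \(x\) with dense orbit lies outside \(\Sigma\). These finitely many statements remain true modulo almost every prime of a field of definition. Modulo such a prime, the orbit of \(x\) avoids \(\Sigma\) and enters a cycle, and \(f\) is \'etale along that cycle.

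The rest is the method of \cite{BGT}. Let \(O\) be the completed ring of integers, with uniformizer \(\varpi\). Present the completed local ring at a point of the cycle as a quotient of \(O[[t_1,\dots,t_e]]\), with \(e\) minimal. The return map lifts to \(\Phi\in O[[t]]^e\), where modulo \(\varpi\) the constant term vanishes and the linear part is invertible. So \(\varpi^{-1}\Phi(\varpi t)\) converges on the closed unit polydisc and is invertible and affine modulo \(\varpi\). Some iterate is then congruent to the identity modulo any prescribed power of \(\varpi\).

By \cite{Poo}, the orbits of a map close enough to the identity are analytic functions of time on \(\Z_p\). Thus each residue class of times, for a suitable modulus, contains either finitely many returns to a closed set or all large times. For a proper closed set the second case contradicts density.
\end{proof}

\section{Canonical divisors in towers}\label{towers}

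We compare \(\Q\)-Cartier divisors by pulling them back to a common model. We write \(D\leq D'\) if \(D'-D\) is effective, and \(D\preceq D'\) if it is pseudoeffective.

For a normal projective variety \(V\) of dimension \(r\), let \(V^c\to V\) be the relative canonical model of a resolution \cite{BCHM}, and put \(P(V)=K_{V^c}\). This divisor is ample over \(V\). On a smooth model \(W\to V^c\) we have \(K_W=P(V)+N\), with \(N\) effective and exceptional over \(V^c\). If \(H\) is an ample Cartier divisor on \(V\), then \(P(V)+2rH\) is nef by the cone theorem \cite[Theorem 3.7]{KM}. So \(P(V)+(2r+1)H\) is ample on \(V^c\).

\begin{lemma}\label{monotone}
Let \(V'\to V\) be a finite surjective map of normal projective varieties, \'etale outside an effective Cartier divisor \(D\subset V\). Then \(0\leq P(V')-P(V)\leq D\), and the image of this difference on \(V'\) is the ramification divisor.
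\end{lemma}
\begin{proof}
We use the negativity lemma \cite[Lemma 3.39]{KM} twice. On resolutions, \(K_{W'}\geq K_W\geq P(V)\). So \(P(V')-P(V)\) has effective image on \(V'^c\), and its negative is nef over \(V'^c\). Next let \(\bar V\) be the normalization of \(V^c\) in \(\kk(V')\). The image of \(P(V')\) on \(\bar V\) is at most \(K_{\bar V}\leq P(V)+D\), and \(P(V')\) is nef over \(\bar V\). The last assertion is the Hurwitz formula.
\end{proof}

A \emph{tower} is a chain \(V_0\leftarrow V_1\leftarrow\cdots\) of finite surjective maps of normal projective varieties of dimension \(r\geq1\), with ample base point free divisors \(H_j\sim dH_{j+1}\). We require \(V_{j+1}\to V_j\) to be \'etale outside a member of \(|bH_j|\), with \(b\) independent of \(j\). Put
\[
H=H_0,\qquad A_j=P(V_j)+(2r+1)H_j,\qquad v_i(j)=A_j^i\cdot H^{r-i},
\]
where intersection numbers are divided by the degree over \(V_0\). Constants \(C\) in this section depend only on the tower.

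By Lemma~\ref{monotone}, \(\pm(A_{j+1}-A_j)\preceq Cd^{-j}H\), and so \(A_j\preceq CH\). The \(A_j\) are nef, so
\[
v_i(j)=v_i(\infty)+O(d^{-j})\qquad\text{and}\qquad v_{i+1}(j)\leq Cv_i(j).
\]
Let \(\nu\) be the largest \(i\) with \(v_i(\infty)>0\). We call it the \emph{numerical dimension} of the tower.

\begin{lemma}\label{comparison}
Let \(V'_j\to V_j\) be a compatible family of finite maps between towers of the same numerical dimension, with \(H'_j\) the pullback of \(H_j\). There is \(C\) such that, for each \(0<t\leq1\), we have \(A'_j\preceq C(A_j+tH)\) for all large \(j\).
\end{lemma}
\begin{proof}
Put \(M=A_j+tH\) and \(M'=A'_j+tH\), so \(M\leq M'\). Siu's inequality \cite[Theorem 2.2.15]{Laz} gives
\[
M'\preceq r\,\frac{M'\cdot M^{r-1}}{M^r}\,M\preceq r\,\frac{M'^r}{M^r}\,M.
\]
As \(j\to\infty\), both volumes tend to polynomials in \(t\) with nonnegative coefficients, vanishing to order exactly \(r-\nu\) at \(0\).
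\end{proof}

\begin{proposition}\label{convexity}
Given a tower and \(\tau>0\), there are \(\varepsilon>0\) and \(l_0\) with the following property. Suppose that \(k\geq l_0\), that \(j\geq k+l_0\), and that \(P(V_k)+\varepsilon H_k\) is pseudoeffective. Then there is an effective \(\Q\)-divisor \(F\preceq\tau A_k\), on a smooth model of \(V_j\), which contains every ramification divisor of \(V_j\to V_k\) with coefficient at least \(1\).
\end{proposition}
\begin{proof}
Put \(\delta=d^{-k}\), \(Q=P(V_j)-P(V_k)\), \(M=A_j+\delta H\) and \(v_i=v_i(j)\). We have \(Q\preceq C\delta H\) by Lemma~\ref{monotone}, and \(Q\preceq A_j+\varepsilon\delta H\) by hypothesis.

For \(i<\nu\) and \(j\) large, the first bound gives
\[
Q\cdot A_j^i\cdot H^{r-1-i}\leq C\delta v_{i+1}.
\]
For \(i\geq\nu\), log concavity gives \(v_{i+1}/v_i\leq v_{\nu+1}/v_\nu\leq Cd^{-j}\). So the second bound gives
\[
Q\cdot A_j^i\cdot H^{r-1-i}\leq(Cd^{-l_0}+\varepsilon)\,\delta v_i.
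\]
Expanding the powers of \(M\) and comparing terms, we obtain
\begin{equation}\label{smallQ}
Q\cdot M^{r-1}\leq\gamma M^r,\qquad\gamma=C(d^{-l_0}+\varepsilon).
\end{equation}

We next enlarge \(M\) to a nef divisor which contains the ramification. Choose a smooth model \(W\), dominating \(V_j^c\) and \(V_k^c\), on which the strict transform \(R\) of the reduced ramification divisor is smooth. Then \(R\leq Q\). With \(c=2r+1\), write \(K_W+cH_j=A_j+N\).

Each component of \(R\) has a generically finite map to \(\P^{r-1}\) given by sections of \(H_j\). So \(K_R+cH_j\) has a nonzero section on each component. By Kawamata--Viehweg vanishing, \(H^1(W,K_W+cH_j)=0\), and these sections lift. There is therefore \(D\in|K_W+R+cH_j|\) containing no component of \(R\).

For \(m\) sufficiently divisible, resolve the linear system spanned by \(mD\) and \(m(N+R)+|mA_j|\), and let \(m\Gamma\) be its fixed part. Then \(\Gamma\leq D\) and \(\Gamma\leq N+R\). Put \(F=N+R-\Gamma\). This divisor is effective and contains the strict transform of \(R\), and \(A_j+F\) is nef. Since \(M\) comes from \(V_j^c\), we have \(N\cdot M^{r-1}=0\). By \eqref{smallQ}, \(F\cdot M^{r-1}\leq\gamma M^r\).

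For \(r=1\) this already gives \(F\preceq\gamma M\). For \(r\geq2\), scale so that \(M^r=1\), and put \(a=M^{r-1}\cdot(M+F)\) and \(a'=(M+F)^r\). Then \(1\leq a\leq1+\gamma\) and \(1\leq a'\leq a^r\). Let \(\lambda\) be the largest number with \(\lambda(M+F)\preceq M\). Diskant's inequality for nef and big classes \cite[Theorem F]{BFJ} states that
\[
a^{r/(r-1)}-a'^{\,1/(r-1)}\geq\bigl(a^{1/(r-1)}-\lambda a'^{\,1/(r-1)}\bigr)^r.
\]
So \(\lambda\to1\) as \(\gamma\to0\). Finally, \(F\preceq(\lambda^{-1}-1)M\) and \(M\preceq CA_k\).
\end{proof}

To check the pseudoeffectivity hypothesis we will use a standard argument with rational curves; compare \cite[IV.4 and V.2]{Kol}. Let \(V\subset X\) be a subvariety and \(z\) a geometric generic point of \(V\). Let \(\rho(\delta)\) be the largest dimension of a subvariety swept out by an irreducible family of rational curves in \(V\), of degree at most \(\delta\), through \(z\).

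\begin{lemma}\label{curves}
Suppose that \(\rho=\rho(\delta)=\rho(\delta+\delta')>0\), with \(\delta'\geq\delta\). Then the subvariety \(\Phi_z\) attaining \(\rho(\delta)\) is unique and is the generic fiber of a rational fibration of \(V\). It has degree at most \(\delta^\rho\), and it contains every rational curve of degree at most \(\delta'\) through \(z\).
\end{lemma}
\begin{proof}
Work on a resolution. Let \(y\) be a generic point of \(\Phi_z\), let \(C\) be a curve of the family through \(y\), and let \(C'\) be a rational curve of degree at most \(\delta'\) through \(y\). Both curves are free, so \(C\cup C'\) can be smoothed keeping \(z\) fixed \cite[II.7.6]{Kol}. Take a maximal irreducible family of curves through \(z\) containing the smoothing. Its locus is defined over \(\overline{\kk(z)}\) and contains \(y\), so it contains \(\Phi_z\). By maximality of the dimension it equals \(\Phi_z\), and so \(C'\subset\Phi_z\).

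Thus every choice of \(\Phi_y\) equals \(\Phi_z\). Since \(y\) is also generic in \(V\), this proves everything except the degree bound. A section of \(mH\) on \(\Phi_z\) vanishing to order greater than \(m\delta\) at the smooth point \(z\) vanishes on all curves of the family. Counting jets gives the bound.
\end{proof}

\section{Points of small discriminant}\label{points}

We take limits of heights along ultrafilters, as in \cite{BDHS}. Fix an ultrafilter on an index set, and \emph{scales} \(t_i\) tending to infinity along it. A \emph{limit point} of a projective variety is a family \(P=(P_i)\) of points of bounded degree and height \(O(t_i)\). We regard it as a point over the ultrapower of \(\kk\). It is \emph{generic} if it lies in no proper closed \(\kk\)-subset. Put \(\hgt_D(P)=\lim h_D(P_i)/t_i\). At a generic point this is nonnegative for pseudoeffective \(D\).

Give the places of \(\kk\) over each prime \(p\) the Galois-invariant measure of mass \(\log p\). The \emph{weight} of a family of sets of places is the limit of their measures divided by \(t_i\). Finitely many primes have weight zero, so choices of integral models do not matter. Let \(\rad(S,P)\) be the weight of the places at which \(P_i\) reduces into a closed set \(S\). Let \(\ram(P)\) be the weight of the places ramified in \(\Q(P_i)\), and call \(P\) \emph{unramified} if \(\ram(P)=0\). We use four facts.

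\begin{enumerate}
\item[(H1)] If \(P\) is unramified and lies outside an effective Cartier divisor \(D\), then \(\rad(D,P)\leq\hgt_D(P)\).
\item[(H2)] Let \(Z'\to Z\) be a finite surjective map of normal varieties, and let \(P'\) lie over an unramified generic point \(P\). Let \(F\) be an effective \(\Q\)-Cartier divisor on a birational model of \(Z'\). Let \(E\subset Z'\) be a union of prime divisors, each with ramification index at most \(e\) and coefficient at least \(1\) in \(F\). Then, for some \(S\subset Z\) of codimension at least two,
\[
\rad(E,P')\leq e\hgt_F(P')+\rad(S,P).
\]
\item[(H3)] If \(P'\) lies over \(P\) under a finite map which is \'etale outside \(S'\), then \(\ram(P')\leq\ram(P)+\rad(S',P')\).
\item[(H4)] If \(P\) is unramified and generic in a smooth \(W\), and \(D\) has simple normal crossings, then \(\hgt_{K_W+D}(P)\leq\rad(D,P)\).
\end{enumerate}
For (H1), a nonzero local intersection number at an unramified place is at least \(1\). For (H2), it follows that away from codimension two, a nonzero local intersection number of \(P'\) with \(E\) is at least \(1/e\). Fact (H3) is the Chevalley--Weil theorem, and (H4) is Vojta's inequality.

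\begin{lemma}\label{codimtwo}
Let \(P_j\) be compatible unramified generic limit points of a tower. Then \(\hgt_{A_j}(P_j)\leq(2r+1)\hgt_{H_j}(P_j)\), and \(\rad(S,P_0)=0\) for every \(S\subset V_0\) of codimension at least two.
\end{lemma}
\begin{proof}
The first claim is (H4) with \(D=0\). For the second, take a resolution \(W\to V_j\) on which the preimage of \(S\) is a reduced divisor \(E\). A finite map \(V_j\to\P^r\) given by sections of \(H_j\) induces a map \(W\to\P^r\) which contracts \(E\). So \(E\preceq K_W+(r+1)H_j\). By (H1) and (H4),
\[
\rad(S,P_0)=\rad(E,P_j)\leq(r+1)d^{-j}\hgt_H(P_0).
\]
Now let \(j\to\infty\).
\end{proof}

For the rest of the section, let \((x_m)\) be a dense orbit of a system \((X,f)\). Fix integers \(n_i\to\infty\) and a nonprincipal ultrafilter in \(i\). Let \(\xi_k=(x_{n_i-k})_i\), taken with scales \(d^{n_i-k}\), and assume:
\begin{equation}\label{escape}
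\text{each proper closed subset of \(X\) contains \(\xi_k\) for only finitely many \(k\geq0\).}
\end{equation}
Given a nonprincipal ultrafilter \(\fu\) in \(k\), let \(\eta_l=(x_{n_i-k-l})_{k,i}\), with the same scales. Here limits are taken first in \(i\) and then along \(\fu\). The \(\eta_l\), for \(l\in\Z\), are unramified generic points. We take for \(\F\) the algebraic closure of \(\kk(\eta_0)\) in the ultrapower, so that \(\eta\) is a ray.

Replacing \(\fu\) by \(\fu+1\) replaces \(\eta_l\) by \(\eta_{l+1}\) and changes the scales by a constant. Fix a weak limit point of the uniform measures on \(\{1,\dots,N\}\). It is a shift-invariant probability measure on the nonprincipal ultrafilters.

We will consider only countably many properties of \(\fu\). Each is built from countably many conditions of the form ``a given bounded sequence tends to zero along \(\fu\)'', and so is Borel. By Poincar\'e recurrence, almost every \(\fu\) is \emph{recurrent}: any such property of \(\fu+l\) also holds for \(\fu+l+p\), for infinitely many positive and infinitely many negative multiples \(p\) of any given integer. Recurrence is used in a similar way in \cite{Gig}.

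\begin{lemma}\label{positive}
Let \(\fu\) be recurrent, let \((X',f')\) be a cover, and let \(\zeta\) be a point of \(X'\) above some \(\eta_l\). Then \(\rad(D,\zeta)>0\) for every ordinary divisor \(D\subset X'\).
\end{lemma}
\begin{proof}
Say \(f'\) lifts \(f^p\). By Lemma~\ref{orbits}, all lifts of the \(\eta_j\) are unramified, and \(f'\) maps the lifts of \(\eta_{j+p}\) bijectively to those of \(\eta_j\).

Suppose that \(\rad(D,\zeta)=0\). By recurrence, the same holds for a lift of \(\eta_{l-pq}\) for infinitely many \(q>0\). So one lift \(\zeta'\) of \(\eta_l\) has \(\rad(f'^{-q}(D),\zeta')=0\) for infinitely many \(q\). As \(D\) is ordinary, these preimages have infinitely many components in all.

Let \(X^\circ\) be the smooth locus of \(X'\) with a large number of those components removed. Each relation among their classes in the cohomology of a fixed resolution gives a logarithmic \(1\)-form. So we can arrange that the quasi-Albanese variety of \(X^\circ\) has dimension greater than \(n\). The closure of the image of \(X^\circ\) is then not a translate of a subgroup. Its quotient \(Z\) by its stabilizer has positive dimension. A subvariety of a semiabelian variety with trivial stabilizer is of log general type \cite[Theorem 3]{Abr}.

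Let \((W,\partial)\) be a log smooth compactification of a resolution of \(Z\). By Lemma~\ref{codimtwo}, \(\rad(X'\setminus X^\circ,\zeta')=0\), so the image of \(\zeta'\) meets \(\partial\) with weight zero. By (H4), the big divisor \(K_W+\partial\) has height zero at that image. Hence the field
\[
K(\zeta')=\{u\in\kk(X'):u(\zeta')\text{ has height zero}\}
\]
is larger than \(\kk\). It is algebraically closed in \(\kk(X')\).

By recurrence, for some \(q>0\) the lifts of \(\eta_l\) and of \(\eta_{l+pq}\) give the same multiset of such fields. For a lift \(\chi\) of \(\eta_{l+pq}\) we have \((f'^q)^*K(f'^q\chi)\subset K(\chi)\). Summing transcendence degrees shows that all these extensions are algebraic. So pullback followed by relative algebraic closure permutes the fields, and an iterate of \(f'\) preserves \(K(\zeta')\).

By Lemma~\ref{chow}, \(K(\zeta')\) is the function field of a positive-dimensional factor of that iterate. By Lemma~\ref{orbits}, the image of \(\zeta'\) in this factor consists of points of finitely many dense orbits, with heights comparable to \(d^{n_i-k}\). So some element of \(K(\zeta')\) has positive height, a contradiction.
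\end{proof}

\begin{proposition}\label{arithmetic}
If \(\fu\) is recurrent, every ray consisting of unramified points is equivalent to \(\eta\).
\end{proposition}
\begin{proof}
The unramified elements of \(\F\) form a field \(\Omega\supset\kk(\eta)\). It suffices to show that \(\varphi_\Omega=\varphi_\eta\). For then a ray \(\alpha\) over \(\Omega\) has \(\varphi_\alpha\geq\varphi_\eta\), while \(\|1-\varphi_\alpha\|=\|1-\varphi_\eta\|\).

\emph{Step 1: \(\Omega\) is Galois over a finite extension of \(\kk(\eta)\).} A finite extension \(E=\kk(\eta)(u)\) gives a tower: let \(Z_j\) be the normalization of \(X\) in the extension \(\kk(\eta_j,u)/\kk(\eta_j)\). For large \(j\) this does not depend on \(u\). Write \(\nu(E)\) for the numerical dimension, and \(\Xi_j\) for the ramification divisor of \(Z_j\to X\).

By Lemma~\ref{monotone}, \(P(Z_j)-P(X)\) is effective and contains \(\Xi_j\). It is also \(\preceq A_j\). So (H2), (H3) and Lemma~\ref{codimtwo} give, at the tautological limit point and for large \(j\),
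\begin{equation}\label{rambound}
\ram(u)\leq\rad(\Xi_j)\leq[E:\kk(\eta)]\hgt_{A_j}.
\end{equation}
With Lemma~\ref{codimtwo}, this shows that \(E\subset\Omega\) if and only if \(\hgt_{A_j}\to0\).

Choose \(E\subset\Omega\) with \(\nu(E)\) maximal. Let \(E'\subset\Omega\) be a finite extension of \(E\), and let \(\sigma\in\Gal(\F/E)\). Then \(\sigma E'\supset E\) and \(\nu(\sigma E')=\nu(E')=\nu(E)\). By Lemma~\ref{comparison}, the heights \(\hgt_{A_j}\) for \(\sigma E'\) tend to zero. So \(\sigma E'\subset\Omega\).

Thus the stabilizer of \(\Omega\) in \(\Gal(\F/\kk(\eta))\) is open. Its fixed field \(E_*\subset\Omega\) is finite over \(\kk(\eta)\), and \(\Omega/E_*\) is Galois.

\emph{Step 2: \(E_*\) comes from a cover.} Shifting \(\fu\) does not change \(E_*\), and \(\kk(\eta)\) has countably many finite extensions. By recurrence, there are \(p>0\) and an automorphism \(s'\) of \(E_*\) with \(s'(\eta_j)=\eta_{j+p}\) for all \(j\). Write \(E_*=\kk(\eta)(u)\) and \(E_j=\kk(\eta_j,u)\). For large \(l\), both \(u\) and \(s'(u)\) generate \(E_{l+p}\) over \(\kk(\eta_{l+p})\), so
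\[
s'(E_l)=E_{l+p}=\kk(\eta_{l+p})\cdot E_l.
\]
Hence the fields \(E_{l+pq}\) are the successive levels of a ray of a cover \((X',f')\). By scaling, \(\|\varphi_{E_{l+pq}}-\varphi_{\eta_{l+pq}}\|\to0\) as \(q\to\infty\). So \(\varphi_{E_*}=\varphi_\eta\).

\emph{Step 3: \(\varphi_\Omega=\varphi_{E_*}\).} Otherwise some finite Galois extension \(E\subset\Omega\) of \(E_*\) is ramified on a set of valuations of positive measure. Let \(Z_j\) be its tower. By transience and Lemma~\ref{divisors}(3), we can find one of these valuations and a large level \(j=l+pq\) at which its center \(D\subset X'\) is ordinary and not postcritical.

The Galois cover \(Z_j\to X'\) is ramified along every divisor above \(D\). No iterate of \(f'\) is branched along \(D\), so for every later level \(j'\equiv j\pmod p\), the whole preimage of \(D\) lies in \(\Xi_{j'}\). By \eqref{rambound}, the lift of \(\eta_j\) meets \(D\) with weight zero. This contradicts Lemma~\ref{positive}.
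\end{proof}

\section{Dynamical Mordell--Lang in the polarized case}\label{mainproof}

We now prove Theorem~\ref{main}. After finitely many points are discarded, the components of the closure of an orbit are permuted cyclically. We may pass to an iterate and to the normalization of a component. It then suffices to show that a dense orbit \((x_m)\) of a system \((X,f)\) meets each proper closed subset in a finite set.

Take a counterexample with \(n=\dim X\) minimal. By Theorem~\ref{parabolicdml}, \(f\) is not parabolic. So the factor \(\pi:X\dashrightarrow Y\) of Theorem~\ref{rigidity} has positive dimension and is not parabolic.

Among the proper subvarieties which meet the orbit in a dense subset, choose \(V_0\) of maximal dimension \(r\geq1\). Inductively, choose a subvariety \(V_{k+1}\) with the same property and with \(f(V_{k+1})=V_k\). The \(V_k\) are distinct, since a periodic proper subvariety contains no point with dense orbit. By maximality of \(r\), any infinite family of them is dense in \(X\).

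Fix a divisor \(B\in|bH|\) over whose complement \(f\) is \'etale. After dropping some initial terms, no \(V_k\) lies in \(B\), in \(B_f\), or in the indeterminacy locus of \(\pi\). The normalizations of the \(V_k\) then form a tower, which we denote by the same letters.

Enumerate the proper closed subsets of \(V_0\). Choose \(n_i\geq i\) so that \(x_{n_i-i}\in V_i\) and \(x_{n_i}\) avoids the first \(i\) of them. Then \(\xi_k\) is generic in \(V_k\), and \eqref{escape} holds. Let \(\fu\) be recurrent.

\begin{lemma}\label{psef}
For every \(\varepsilon>0\), the divisor \(P(V_k)+\varepsilon H_k\) is pseudoeffective for \(\fu\)-almost all \(k\).
\end{lemma}
\begin{proof}
Otherwise, for \(\fu\)-almost all \(k\), a resolution of \(V_k\) is covered by curves \(C\) with \((K+\varepsilon H_k)\cdot C<0\) \cite{BDPP}. By \cite{MM}, \(V_k\) is then covered by rational curves of degree at most \(2r/\varepsilon\).

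Write \(\rho_k\) for the function of Lemma~\ref{curves} on \(V_k\). Choose \(\delta\) maximizing \(\rho=\lim_\fu\rho_k(\delta)\), so \(\rho>0\). The lemma gives fibrations of the \(V_k\) whose generic fibers \(\Phi_k\) have dimension \(\rho\) and bounded degree. Their ultraproduct is a subvariety of \(X\) which lies in no proper closed \(\kk\)-subset.

By recurrence, \(\fu+p\) gives the same \(\rho\) and the same type for some \(p>0\). The variety \(f^p(\Phi_{k+p})\) is swept out by rational curves of bounded degree through a generic point of \(V_k\). By Lemma~\ref{curves}, it is a generic fiber of the fibration of \(V_k\), for \(\fu\)-almost all \(k\). So Lemma~\ref{chow} gives a cover \(X'\) and a factor \(X'\dashrightarrow Y'\) of dimension \(n-\rho\).

For \(\fu\)-almost all \(k\), the fibers of \(V_k\) are parametrized by a closed subset of \(Y'\) of dimension \(r-\rho\). A general point of \(V_k\) has a lift to \(X'\) which maps into this subset. By Lemma~\ref{orbits}, a dense orbit in \(Y'\) meets it infinitely often. This contradicts the minimality of \(n\).
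\end{proof}

\begin{lemma}\label{siblings}
Fix \(m\), and for each \(k\) let \(\zeta_k\) be a limit point of \(V_{k+m}\) above \(\xi_k\). Then \(\lim_\fu\ram(\zeta_k)=0\).
\end{lemma}
\begin{proof}
Let \(\tau>0\). By Lemma~\ref{psef} and Proposition~\ref{convexity}, there is \(l\geq m\) such that, for \(\fu\)-almost all \(k\), a divisor \(F\preceq\tau A_k\) contains the ramification divisors of \(V_{k+l}\to V_k\). Lift \(\zeta_k\) to a point \(\zeta'_k\) of \(V_{k+l}\). By Lemma~\ref{codimtwo}, \(\hgt_F(\zeta'_k)\leq C\tau\). Here and below \(C\) is independent of \(k\), \(l\) and \(\tau\).

By (H3) and Lemma~\ref{codimtwo}, it suffices to bound the weight of the places at which \(\zeta'_k\) reduces into a ramification divisor \(E\) of \(V_{k+l}\to V_k\). Fix an integer \(q\). By (H2), the divisors \(E\) of ramification index at most \(d^{nq}\) contribute at most \(Cd^{nq}\tau\).

For the other divisors we work on \(X\). Let \(S\) be the union of the totally periodic divisors and a subset of codimension two, outside which \(X\) and the branch divisor of \(f^l\) are smooth. Then \(\rad(S,\eta_0)=0\). For the second part this is Lemma~\ref{codimtwo}. For a totally periodic \(D\) of period \(p\), it follows from \(\rad(D,\eta_0)=\rad(D,\eta_{pj})=O(d^{-pj})\). So we may discard every \(E\) whose image in \(V_k\) lies in \(S\).

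Over the complement of \(S\), the map \(f^l\) has the local form \((u_1^e,u_2,\dots,u_n)\). So a remaining \(E\) of index greater than \(d^{nq}\) lies in an ordinary divisor \(D\subset X\) with \(e_l(D)>d^{nq}\). Each application of \(f\) contributes at most \(d^n\) to this index. Hence \(D_j=f^{l-j}(D)\) is a ramification divisor of \(f\) for some \(q<j\leq l\).

Now \(D_j\subset f^*B\), and \(e_j(D_j)\leq Cd_1^{\,j}\) by Lemma~\ref{divisors}. The height of \(f^*B\) at any \(j\)-th preimage of \(\eta_0\) is at most \(Cd^{-j}\). Applying (H2) to \(f^j\), we conclude that
\[
\lim_\fu\ram(\zeta_k)\leq Cd^{nq}\tau+C\sum_{j>q}(d_1/d)^j.
\]
Let \(\tau\to0\), and then \(q\to\infty\).
\end{proof}

\begin{corollary}\label{descends}
For every \(m\), the point \(\pi(\xi_{k+m})\) is rational over \(\kk(\xi_k)\) for \(\fu\)-almost all \(k\).
\end{corollary}
\begin{proof}
Otherwise we may choose conjugates \(\zeta_k\) of \(\xi_{k+m}\) over \(\kk(\xi_k)\) with \(\pi(\zeta_k)\neq\pi(\xi_{k+m})\). Lift them through all later levels of the tower. By Lemma~\ref{siblings}, this gives a ray of unramified points above \(\eta_0\). It is equivalent to \(\eta\) by Proposition~\ref{arithmetic}. But it has a different image in \(Y\), contrary to Theorem~\ref{rigidity}.
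\end{proof}

This is the situation of Example~\ref{memory}. To exclude it we need one more lemma.

\begin{lemma}\label{relative}
Suppose that \(V_0\) dominates \(Y\). Then every limit point \(z\) with \(f^k(z)=\xi_0\) and \(\pi(z)=\pi(\xi_k)\) is unramified.
\end{lemma}
\begin{proof}
In the notation of Section~\ref{rays}, consider the points \(z'\in X(\F)\) with \(f^k(z')=f^k(\omega_0)\) and \(\pi(z')=\pi(\omega_0)\). They generate the function field of a finite Galois cover \(Z\to X\). Each \(z'\) lifts successively to the fibers \(L_l\), so by Theorem~\ref{rigidity} it lies in \(S_0\). Hence \(\varphi_{\kk(Z)}\geq\varphi_\omega\).

Let \(Z_j\to X\) be the normalization in the extension \(\kk(Z)\kk(\omega_j)/\kk(\omega_j)\). By Lemma~\ref{purity}, transported by \(s^j\), it is \'etale outside \(B_f\). By (H1) and (H3), a point of \(Z_j\) above \(\xi_{k+j}\) has \(\ram=O(d^{-j})\), measured at the scales of \(\xi_k\). Its image in \(Z\) lies above \(\xi_k\). The Galois group permutes the points of \(Z\) above \(\xi_k\) transitively, so they are all unramified.

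It remains to see that \(z\) is the image of one of them under one of the maps \(z':Z\to X\). Consider \((f^k,\pi):X\dashrightarrow X\times_{Y,g^k}Y\). Restrict to the open subset of the target where \(\pi\) is defined and \(g^k\) is \'etale. This subset contains \((\xi_0,\pi(\xi_k))\), because \(V_0\) dominates \(Y\). Over it the map is finite with normal target, so every component of its fiber square dominates \(X\). These components are the graphs of the \(z'\), and \((\xi_k,z)\) lies on one of them.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
Suppose first that \(\dim Y=n\), so that \(\pi\) is birational. Let \(c_k\leq d^n\) be the degree of \(V_{k+1}\to V_k\). Then
\[
1\leq\deg V_k=d^{-rk}c_0\cdots c_{k-1}\deg V_0.
\]
So \(\{k:c_k>1\}\) has positive lower density, and we may choose a recurrent \(\fu\) containing it. This contradicts Corollary~\ref{descends}.

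Hence \(0<\dim Y<n\). By minimality of \(n\), every \(V_k\) dominates \(Y\). So the points \(\pi(\xi_k)\) form a ray of \(Y\) and satisfy \eqref{escape}. Choose \(\fu\) recurrent for both \(X\) and \(Y\).

The absolute Galois group of \(\kk(\xi_0)\) has open image in that of \(\kk(\pi(\xi_0))\). Its orbit through the ray \(\pi(\xi)\) is therefore open. So for large \(k\), every point \(y\) with \(g^m(y)=\pi(\xi_k)\) has the form \(\sigma\pi(\xi_{k+m})\), with \(\sigma\) fixing \(\xi_0\). The point \(z=\sigma\xi_k\) is unramified by Lemma~\ref{relative}. By Corollary~\ref{descends}, for \(\fu\)-almost all \(k\) the point \(y\) is rational over \(\kk(z)\), and so it is unramified too.

Thus every ray of \(Y\) above \(\pi(\eta_0)\) consists of unramified points. By Proposition~\ref{arithmetic}, applied to \(Y\), all these rays are equivalent. So \(g\) is parabolic, contrary to Theorem~\ref{rigidity}.
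\end{proof}

\end{document}
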